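\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On Artin's Conjecture: Systems of Additive Forms over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any $R$ additive forms of degree $k$ in $s>Rk^2$ variables are shown to have a common non-trivial zero over a totally imaginary number field, over a $p$-adic field and, for odd $k$, over an arbitrary number field. For each field finitely many degrees are excluded. They are powers of $2$ and do not depend on $R$. If no prime above $2$ has ramification index greater than $3$, only $2$, $4$ and $8$ are excluded.
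\end{abstract}
\maketitle

\section{Introduction}

Consider $R$ additive equations of degree $k$, written as
\begin{align}\label{system}
\mathbf a_1x_1^k+\dots+\mathbf a_sx_s^k=\mathbf 0
\end{align}
with columns $\mathbf a_i$ of length $R$. Over $p$-adic fields and over totally imaginary number fields, Artin's conjectures~\cite{Artin} predict a non-trivial solution as soon as $s>Rk^2$. The analogous prediction for additive forms of differing degrees is false, as Wooley~\cite{W2} showed.

Over $\Q_p$, Davenport and Lewis settled the case $R=1$ in~\cite{DL1} and the case of two forms of odd degree in~\cite{DL2}. Br\"udern and Godinho~\cite{BG} treated pairs of most even degrees, and Kaesberg~\cite{Kae} finished the case $R=2$ for odd $p$ (see also Vargas~\cite{Var}). Her account leaves pairs of degree $2^\tau$ and $3\cdot2^\tau$ over $\Q_2$ undecided for $2\le\tau\le15$.

For general $R$, the bounds valid at all primes grow faster than linearly in $R$. Improving on Davenport and Lewis~\cite{DL3}, Low, Pitman and Wolff~\cite{LPW} required $48Rk^3\log(3Rk^2)$ variables, and Knapp~\cite{Kna} required $4R^2k^2$. Skinner~\cite{Ski} obtained a bound of order $R^2k^2$ over all finite extensions of $\Q_p$. Over totally imaginary number fields, the existence of some bound goes back to Peck~\cite{Peck}.

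This paper reaches the conjectured bound for every $R$, both locally and globally. Let $K$ be a finite extension of $\Q_p$ with ramification index $e$. Call the degree $k$ \emph{exceptional for $K$} if
\begin{align*}
p=2,\qquad k=2^\tau\ \text{ with }\tau\ge1,\qquad\text{and}\qquad k\le\max\{8,\,e(\tau+1)\}.
\end{align*}
Call $k$ exceptional for a number field if it is so for one of its completions. Every such field has finitely many exceptional degrees. If $e\le3$ at all primes above $2$, there are none besides $2$, $4$ and $8$.

\begin{Theorem}\label{global}
Let $L$ be a number field for which $k$ is not exceptional. Suppose that $L$ is totally imaginary or that $k$ is odd. If $s>Rk^2$, then every system \eqref{system} over $L$ has a non-trivial solution in $L$.
\end{Theorem}

\begin{Theorem}\label{local}
Let $K$ be a finite extension of $\Q_p$ for which $k$ is not exceptional. If $s>Rk^2$, then every system \eqref{system} over $K$ has a non-trivial solution in $K$.
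\end{Theorem}

No condition is imposed on the coefficients. For each number field the bound is best possible for infinitely many $k$. Indeed, if $p$ splits completely and $k=p-1$, then $R$ copies of $\sum_{j=0}^{k-1}p^j(x_{j1}^k+\dots+x_{jk}^k)$ in disjoint variables have only the trivial zero in $\Q_p$. The exceptional degrees are not settled here. For them, Lemma~\ref{generic} gives a local solution when $s>2Rk^2$.

Section~\ref{norm} contains the initial reductions, and Section~\ref{comb} collects results on partitions and digit sums. Section~\ref{strategy} describes two ways of producing local solutions. The first compares valuations in a sum over characters and is carried out in Section~\ref{first}. It loses a factor $2$ when $p=2$ and $k=2^\tau$. These degrees are treated in Section~\ref{second}, by a random choice if the residue field is $\F_2$, and otherwise by a covering lemma which is proved in Section~\ref{cover} using the cohomology of finite group schemes. Section~\ref{fields} deduces Theorem~\ref{global} by a form of the circle method that needs only $Rk^2+1$ variables over any number field.

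\section{Normalisation}\label{norm}

Let $O$ be the ring of integers of $K$, let $\pi$ be a uniformiser, and let $\F$ be the residue field, of order $q=p^f$. Let $W\subset O$ be the ring of integers of the maximal unramified subfield, and $[a]\in W$ the Teichm\"uller lift of $a\in\F$. The traces $W\to\Z_p$ and $\F\to\F_p$ are denoted by $\Tr$ and $\tr$. Write $k=p^\tau k_0$ with $p\nmid k_0$. Until the end of Section~\ref{second}, characters have finite order and take values in $\overline\Q_p$, whose valuation $v$ satisfies $v(p)=1$. The columns $\mathbf a_i$ may be assumed integral.

\begin{Definition}
Let $X$ be a finite sequence in a module $G$ of finite length $\ell(G)$. For a submodule $H$, denote by $X\cap H$ and $X\setminus H$ the subsequences of the members inside and outside $H$. The sequence is \emph{$c$-dense} if $|X\setminus H|\ge c\,\ell(G/H)$ for all $H$.
\end{Definition}

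\begin{Lemma}\label{minimal}
Let $c$ be a natural number. Suppose that $|X|>c\,\ell(G)$ and that no member of $X$ is zero. Then there are a submodule $G'\ne0$ and a subsequence $X'$ of $X\cap G'$ with $|X'|=c\,\ell(G')+1$ and $|X'\setminus H|>c\,\ell(G'/H)$ for all proper submodules $H$ of $G'$.
\end{Lemma}
\begin{proof}
Take $G'$ minimal with $|X\cap G'|>c\,\ell(G')$, and any $X'$ of the stated size.
\end{proof}

\begin{Lemma}\label{compact}
Suppose that for every $n$ there are a number $N$ and $k$-th powers $y_i\in O$, not all in $\pi^{kN}O$, with $\sum\mathbf a_iy_i\equiv\mathbf0\bmod\pi^{kN+n}$. Then \eqref{system} has a non-trivial solution in $K$.
\end{Lemma}
\begin{proof}
Division by a power of $\pi^k$ gives a primitive solution modulo $\pi^n$, and the set of primitive vectors in $O^s$ is compact.
\end{proof}

For $p=2$ put $Q=2^{\tau+1}$ and $T=\{t\in W:\Tr t\equiv0\bmod2\}$.

\begin{Lemma}\label{powers}
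If $p$ is odd or $\tau=0$, then $1+p^{\tau+1}O$ consists of $k$-th powers. If $p=2$ and $\tau\ge1$, then so does $1+QT+Q\pi O$.
\end{Lemma}
\begin{proof}
Raising to the power $k_0$ permutes the principal units, so one may assume $k=p^\tau>1$. The logarithm shows that $(1+\mathfrak a)^k=1+k\mathfrak a$ for every ideal $\mathfrak a$ of valuation greater than $1/(p-1)$. This deals with $1+p^{\tau+1}O$ for odd $p$ and with $1+Q\pi O$. By Hensel's lemma, each $t\in T$ has the shape $u+u^2$ with $u\in W$. Then $(1+2u)^k=(1+4t)^{k/2}\equiv1+Qt\bmod2Q$.
\end{proof}

A solution of \eqref{system} is \emph{non-singular} if the columns $\mathbf a_i$ with $x_i\ne0$ have rank $R$.

\begin{Lemma}\label{nonsing}
Let $K'$ be a completion of a number field over which, for all $R$, every system with $s>Rk^2$ has a non-trivial solution. Suppose that the sequence $X$ of columns satisfies $|X\setminus V|>k^2(R-\dim V)$ for all proper subspaces $V$ of $K'^R$. Then there is a non-singular solution.
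\end{Lemma}
\begin{proof}
Use induction on $R$. Take a non-trivial solution, and let $V$ be spanned by the columns it uses. After zero columns are deleted, one has $V\ne0$. If $V$ is proper, the columns outside $V$ give a system in $K'^R/V$ which satisfies the hypothesis and so has a non-singular solution. Multiply this solution by a small non-zero scalar. Its contribution to \eqref{system} is then a small vector in $V$. By the inverse function theorem, that vector is cancelled by a small change of the non-zero coordinates of the first solution.
\end{proof}

\section{Combinatorial Results}\label{comb}

Matroid partitions were introduced into this subject in~\cite{LPW}. They are needed here for modules.

\begin{Lemma}\label{packing}
For a natural number $c$, every $c$-dense sequence contains $c$ disjoint $1$-dense subsequences.
\end{Lemma}
\begin{proof}
Two theorems of Edmonds are used, for which see~\cite[Chapter 11]{Ox}. First, since $Z\mapsto\ell(\langle Z\rangle)$ is increasing and submodular,
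\[
r(Y)=\min_{Z\subset Y}\big(\ell(\langle Z\rangle)+|Y\setminus Z|\big)
\]
is the rank function of a matroid on $X$. Secondly, a matroid has $c$ disjoint bases if $|X\setminus Y|\ge c(r(X)-r(Y))$ for all $Y$. Density gives $r(X)=\ell(G)$. For $Z$ attaining the minimum, it also gives $|X\setminus Y|\ge c\,\ell(G/\langle Z\rangle)-|Y\setminus Z|\ge c(\ell(G)-r(Y))$. Finally, a base has $\ell(G)$ members, at most $\ell(H)$ of which lie in $H$, so it is $1$-dense.
\end{proof}

Let $\sigma(n)$ be the sum of the digits of $n$ in base $p$. This function is subadditive and submultiplicative. For a vector put $\sigma(\mathbf n)=\sum\sigma(n_j)$.

\begin{Lemma}\label{digits}
Let $1\le n\le q-1$, and let $n_0,\dots,n_{f-1}\ge0$ be integers, not all zero, with $\sum n_ip^i\equiv n\bmod q-1$. Then $\sum n_i\ge\sigma(n)$, with equality only if the $n_i$ are the digits of $n$. In particular, positive multiples of $q-1$ have digit sum at least $f(p-1)$.
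\end{Lemma}
\begin{proof}
As long as some $n_i\ge p$, lower it by $p$ and raise $n_{i+1}$ by $1$, with indices modulo $f$. This preserves the congruence, lowers the sum, and ends at the digits of $n$.
\end{proof}

The next lemma is a form of Stickelberger's congruence. Consider the completed group algebra of $(W,+)\cong\Z_p^f$ with coefficients in $W$. Write $\delta_z$ for the group element $z$ and $I$ for the augmentation ideal. This algebra is a power series ring, and $I/I^2=W\otimes_{\Z_p}W$. Multiplication by $[a]$ on the group defines an action of $\F^\times$. Decompose the class of $\delta_1-1$ as $T_0+\dots+T_{f-1}$, where $a$ acts on $T_i$ by $[a]^{p^i}$. Then $\bigoplus I^j/I^{j+1}=W[T_0,\dots,T_{f-1}]$. Put
\[
\theta_n=\frac1{q-1}\sum_{a\in\F^\times}[a]^{-n}(\delta_{[a]}-1),\qquad\text{so that}\qquad\delta_{[a]}=1+\sum_{n=1}^{q-1}[a]^n\theta_n\quad(a\in\F).
\]

\begin{Lemma}\label{stick}
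Let $1\le n\le q-1$ have digits $n_i$. Then $\theta_n\in I^{\sigma(n)}$, and its class modulo $I^{\sigma(n)+1}$ is a unit times $\prod T_i^{n_i}$.
\end{Lemma}
\begin{proof}
One has $\theta_n\in I$, and $a$ acts on $\theta_n$ by $[a]^n$. Lemma~\ref{digits}, applied to the monomials of its leading form, proves everything except that the coefficient is a unit. The function $z\mapsto z^n\bmod p$ is a product of $\sigma(n)$ additive functions. Its linear extension to the group algebra therefore vanishes on $I^{\sigma(n)+1}$. It also vanishes on multiples of $p$, and it takes the value $1$ on $\theta_n$.
\end{proof}

\begin{Definition}
For $\rho>0$, let $\cR(\rho)$ be the ring of those functions on $\F^N$ that can be written as finite sums $\sum c_{\mathbf n}[\mathbf x^{\mathbf n}]$ with $v(c_{\mathbf n})\ge\rho\,\sigma(\mathbf n)$.
\end{Definition}

\begin{Lemma}\label{slope}
Let $\eta$ be a character of $W$ of order dividing $p^j$, where $j\ge1$. If $\rho\,\sigma(\mathbf n)\varphi(p^j)\le1$, then $\mathbf x\mapsto\eta([\mathbf x^{\mathbf n}])$ lies in $\cR(\rho)$.
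\end{Lemma}
\begin{proof}
The values of $\eta$ on $I$ have valuation at least $1/\varphi(p^j)$. Hence $\eta([a])=1+\sum\eta(\theta_m)[a]^m$ with $v(\eta(\theta_m))\ge\sigma(m)/\varphi(p^j)$. Substitute $a=\mathbf x^{\mathbf n}$ and use $\sigma(m\mathbf n)\le\sigma(m)\sigma(\mathbf n)$.
\end{proof}

\section{Strategy}\label{strategy}

The usual approach looks for a non-singular solution to a small modulus, and non-singularity becomes expensive as $R$ grows. Here each variable may take $N$ different valuations, with $N$ large, and any solution is accepted. The first way to find one imitates the method of Delsarte~\cite{Del}, with divisibility in place of positivity. Lettl and Sun~\cite{LS} used valuations of roots of unity in a related way for coverings of groups.

\begin{Definition}
Given $N$ and $n$, a \emph{test function} is a function on the characters of $O/\pi^{kN+n}O$ of the shape $\Phi(\chi)=1+\sum_yc_y\chi(y)$. Here $y$ runs over finitely many $k$-th powers in $O\setminus\pi^{kN}O$, and the $c_y\in\overline\Q_p$ are arbitrary.
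\end{Definition}

\begin{Lemma}\label{test}
Suppose that for all $N$ and $n$ there is a test function all of whose values have valuation at least $\delta fN$. Then \eqref{system} has a non-trivial solution in $K$ if $s\delta>Rk$.
\end{Lemma}
\begin{proof}
Fix $n$ and let $G=(O/\pi^{kN+n}O)^R$. If the congruence in Lemma~\ref{compact} has no solution of the required kind, orthogonality gives
\[
\sum_{\chi\in\widehat G}\ \prod_{i=1}^s\Phi\big(y\mapsto\chi(\mathbf a_iy)\big)=|G|.
\]
Taking valuations yields $s\delta fN\le fR(kN+n)$, which is false for large $N$.
\end{proof}

The second way treats the valuations of one variable as separate variables.

\begin{Lemma}\label{separate}
Let $p=2$ and $k=2^\tau>e(\tau+1)$, and put $U=[\F^\times](1+2kT)$. Suppose that every sequence $X$ in a finite $W$-module $G$ with $|X|>k\ell(G)$ satisfies a non-trivial linear relation with coefficients in $U\cup\{0\}$. Then \eqref{system} has a non-trivial solution in $K$ if $s>Rk^2$.
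\end{Lemma}
\begin{proof}
Take $G$ as in the previous proof, and let $X$ consist of the $\pi^{kj}\mathbf a_i$ with $0\le j<N$. For large $N$ one has $sN>kR(kN+n)=k\ell(G)$. A relation with coefficients $u_{ij}$ gives $y_i=\sum_ju_{ij}\pi^{kj}$. Since $\pi^k\in2k\pi O$, Lemma~\ref{powers} shows that each $y_i$ is a $k$-th power. Now apply Lemma~\ref{compact}.
\end{proof}

\section{Covering Related Auxiliaries}\label{cover}

In this section $p=2$. The aim is to show that a sufficiently dense sequence represents every element of a finite $W$-module with Teichm\"uller coefficients. The central step, Lemma~\ref{weights}, is modelled on the weighted vanishing theorem in Keevash's proof of the additive basis conjecture for vector spaces over $\F_p$~\cite{Kee}. That proof builds on work of Yu, and a version of it was also given by Zhou.

\subsection{A Vanishing Lemma}

Let $\kappa$ be an algebraic closure of $\F$. A \emph{Frobenius module} is a finite-dimensional $\kappa$-space $M=\bigoplus M_t$, graded by positive real numbers, with an additive map $F$ such that $F(cm)=c^2F(m)$ and $F(M_t)\subset M_{2t}$. Submodules are graded and stable under $F$. Put
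\[
\Delta(M)=\sum_tt\dim M_t,\qquad B(M)=\Sym(M)/(m^2-Fm:m\in M).
\]
Thus $B(M)$ is the restricted enveloping algebra of $M$, a graded Hopf algebra in which $M$ is primitive. The squarefree monomials in any homogeneous basis of $M$ form a basis of $B(M)$, so its top degree is $\Delta(M)$. Write $\mathcal G(M)=\operatorname{Spec}B(M)$. For a submodule $M'$, the group scheme $\mathcal G(M/M')$ is a subgroup of $\mathcal G(M)$ with quotient $\mathcal G(M')$.

Let $\kappa[d]$ be the trivial comodule placed in degree $d$. Fix $b>0$ with $M_t=0$ for $t>b$. For a finite-dimensional graded $B(M)$-comodule $A$ put
\[
E_M^\nu(A)=\bigoplus_{d+bi=\nu}\operatorname{Ext}^i(A,\kappa[d]),
\]
and call $\nu$ the \emph{weight}. The sum $E_M(A)$ over all weights is the cohomology of $\mathcal G(M)$ with coefficients in the dual $A^*$.

The dual algebra of $B(M)$ is a tensor product of copies of $\kappa[u]/(u^2)$. Since the characteristic is $2$, it follows that $E_M(\kappa)=\Sym(M)$, where $M_t$ has $i=1$ and weight $b-t\ge0$. Filtering $A$ by degree gives trivial quotients, so $E_M(A)$ is finitely generated over $\Sym(M)$. Consequently only finitely many weights lie below any bound, and each $E^\nu_M(A)$ is finitely generated over $\Sym(M_b)$. If $A$ has non-negative degrees, all weights are non-negative.

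For $m\in M_t$ let $V_m$ be the extension of $\kappa[t]$ by $\kappa[0]$ with class $m$. If $m\ne0$, this is the subcomodule of $B(M)$ spanned by $1$ and $m$. There is an exact sequence
\begin{align}\label{les}
E_M^{\nu-b}(A)\xrightarrow{\,m\,}E_M^{\nu-t}(A)\longrightarrow E_M^\nu(A\otimes V_m)\longrightarrow E_M^\nu(A)\xrightarrow{\,m\,}E_M^{\nu+b-t}(A).
\end{align}
If $0\ne m\in M_b$, then $\kappa m$ is a submodule. In this case $V_m$ is induced from the trivial representation of $\mathcal G(M/\kappa m)$, and its dual is $V_m$ with degrees lowered by $b$. Shapiro's lemma~\cite[I.4.6]{Jan} turns \eqref{les} into an exact sequence of $\Sym(M_b)$-modules
\begin{align}\label{gysin}
E^{\nu-b}_{M/\kappa m}(A)\longrightarrow E^\nu_M(A)\xrightarrow{\,m\,}E^\nu_M(A)\longrightarrow E^\nu_{M/\kappa m}(A).
\end{align}

Let $X$ be a finite sequence of homogeneous elements of $M$. Zero is allowed as a member, with a specified positive degree. Let $\Sigma(X)$ be the sum of the degrees, and put $A(X)=\bigotimes_{x\in X}V_x$. Call $M$ a \emph{chain} if $\dim M_b=1$ and every non-zero homogeneous element is mapped to a non-zero element of $M_b$ by some $F^j$ with $j\ge0$. In a chain, each $M_t$ has dimension at most $1$.

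\begin{Lemma}\label{chain}
Let $M$ be a chain, and let no member of $X$ be zero. If $E_M^\nu(A(X))$ has infinite dimension, then $\nu\ge\frac12\Sigma(X)$.
\end{Lemma}
\begin{proof}
No member $x$ has degree $b$. Otherwise \eqref{les} would make $E^\nu_M(A(X))$ finite-dimensional, because $x$ has finite-dimensional kernel and cokernel on a finitely generated $\kappa[x]$-module.

If the degrees in $X$ are distinct, then $X$ is a regular sequence in $\Sym(M)$. By \eqref{les}, $E_M(A(X))$ is then $\Sym(M)/(X)$ with all weights raised by $\Sigma(X)$, and the claim follows.

Otherwise two members have the same degree $t<b$, and after scaling both equal $x$. Multiplication maps $V_x\otimes V_x$ onto the span of $1,x,x^2$ with kernel $\kappa[t]$. Hence $V_x\otimes V_x$ has a filtration with quotients $\kappa[t]$, $V_{Fx}$ and $\kappa[t]$. Tensor these with the remaining factors of $A(X)$. One of the three resulting comodules has infinite-dimensional cohomology in weight $\nu$. Induction on $|X|$ gives $\nu\ge\frac12\Sigma(X)$ for the middle one, and $\nu\ge t+\frac12(\Sigma(X)-2t)$ for the other two.
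\end{proof}

\begin{Lemma}\label{weights}
For every Frobenius module $M$, all weights of $E_M(A(X))$ are at least
\[
\mu(M,X)=\min_{M'}\big(\Delta(M')+\tfrac12\Sigma(X\setminus M')\big),
\]
where $M'$ runs over the submodules. If $\mu(M,X)=\Delta(M)$, then the product of some subsequence of $X$ is a non-zero element of top degree in $B(M)$.
\end{Lemma}
\begin{proof}
The first claim is proved by induction on $\dim M$, the case $M=0$ being clear. Weights do not decrease when $b$ grows, so one may assume $M_b\ne0$. Suppose that $E=E^\nu_M(A(X))\ne0$ with $\nu<\mu(M,X)$. For $0\ne m\in M_b$ one has $\mu(M,X)\le b+\mu(M/\kappa m,X)$. By induction and \eqref{gysin}, every such $m$ acts injectively on $E$.

Define a submodule $M^0$ by taking the kernel of $F^j$ in degree $b/2^j$ for $j\ge0$, and all of $M_t$ in the other degrees. Then $M^0_b=0$. Put $X^0=X\cap M^0$ and $X^1=X\setminus M^0$. Each $x\in X^1$ has a non-zero iterate $m_x=F^jx$ in $M_b$. Let $\Pi\in\Sym(M_b)$ be the product of all the $m_x$ and one further non-zero element of $M_b$. As $\Pi$ acts injectively, the Nullstellensatz gives a point in the support of $E$ at which $\Pi$ does not vanish. This point is a non-zero linear form $\eta$ on $M_b$ with $\eta(m_x)\ne0$ for all $x\in X^1$.

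Put $\overline M=M/\ker\eta$. For $0\ne m\in\ker\eta$, Nakayama's lemma shows that $\eta$ lies in the support of $E/mE$. By \eqref{gysin}, it then lies in the support of $E^\nu_{M/\kappa m}(A(X))$. Repeating this along a basis of $\ker\eta$ shows that $\eta$ lies in the support of $E^\nu_{\overline M}(A(X))$. Since $\eta\ne0$, this module is non-zero in arbitrarily large cohomological degrees.

Define $\overline M{}^0$ in the same way as $M^0$. It contains a copy of $M^0$, and $C=\overline M/\overline M{}^0$ is a chain. The members of $X^0$ vanish in $C$, and those of $X^1$ do not. The Lyndon--Hochschild--Serre spectral sequence~\cite[I.6.6]{Jan} reads
\[
H^i\Big(\mathcal G(\overline M{}^0),\,A(X^0)^*\otimes H^j\big(\mathcal G(C),A(X^1)^*\big)\Big)\Longrightarrow H^{i+j}\big(\mathcal G(\overline M),A(X)^*\big).
\]
Filter the inner cohomology group by degree. One obtains non-zero classes in $E^{\nu_0}_{\overline M{}^0}(A(X^0))$ and $E^{\nu_1}_C(A(X^1))$ with $\nu_0+\nu_1=\nu$, whose cohomological degrees have arbitrarily large sum. Only finitely many pairs $(\nu_0,\nu_1)$ occur, and the first space is finite-dimensional because $\overline M{}^0_b=0$. So for one of these pairs the second space has infinite dimension, and Lemma~\ref{chain} gives $\nu_1\ge\frac12\Sigma(X^1)$.

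By induction $\nu_0\ge\mu(\overline M{}^0,X^0)$. Intersecting submodules with $M^0$ shows that this is at least $\mu(M^0,X^0)$. Therefore
\[
\nu\ge\mu(M^0,X^0)+\tfrac12\Sigma(X^1)\ge\mu(M,X),
\]
a contradiction.

For the second claim, let $d$ be the largest degree in the image of the multiplication map $A(X)\to B(M)$. This image is a comodule with quotient $\kappa[d]$. Hence $\operatorname{Hom}(A(X),\kappa[d])\ne0$, and the first claim gives $d\ge\Delta(M)$.
\end{proof}

\subsection{Covering a Finite Module}

The passage from Lemma~\ref{weights} to sums uses the group algebra, as in Olson's work~\cite{Ols}, but with a filtration adapted to the given sequence.

\begin{Lemma}\label{covering}
Let $G$ be a finite $W$-module with $2^\gamma G=0$, and let $X$ be $c$-dense with $c\ge2(2^\gamma-1)/\gamma$. Then every element of $G$ has the shape $\sum_{x\in X}[a_x]x$ with $a_x\in\F$.
\end{Lemma}
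\begin{proof}
Assume $G\ne0$ and delete the zero members of $X$. It suffices to find a submodule $G_1\ne0$ all of whose elements are represented by $X\cap G_1$. Indeed, $X\setminus G_1$ is $c$-dense in $G/G_1$, so that induction on the length applies.

\emph{Choice of a filtration.} Consider functions $w:G\setminus\{0\}\to[0,\infty)$, not identically zero and extended by $w(0)=\infty$, such that all sets $\{w\ge t\}$ are submodules and $w(2g)\ge2w(g)$. Put
\[
\Sigma(w)=\sum_{x\in X}w(x),\qquad\Delta(w)=\int_0^\infty\ell(\{w>t\})\,dt.
\]
Up to scaling these functions form a compact set, so $\Sigma/\Delta$ attains a maximum $r$. The function equal to $2^j$ on $2^jG\setminus2^{j+1}G$ has $\Sigma\ge|X|\ge c\,\ell(G)$. For $G\cong\bigoplus W/2^{e_i}W$, it has $\Delta=\sum(2^{e_i}-1)\le\ell(G)(2^\gamma-1)/\gamma$. Thus $r\ge2$.

Let $w$ attain the maximum, and put
\[
G_1=\{w>0\},\qquad D=\bigoplus_{t>0}\{w\ge t\}/\{w>t\}.
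\]
Then $D$ is a graded $\F$-space, and doubling induces maps $D_t\to D_{2t}$. Let $Y$ be the sequence of the leading terms $\bar x\in D_{w(x)}$ of the members of $X\cap G_1$. Let $D'$ be a graded subspace stable under doubling. Multiply $w$ by $1+\varepsilon$ on the elements whose leading term lies in $D'$. For small $\varepsilon>0$ the result is again a function of the kind considered. Maximality gives $\Sigma(Y\cap D')\le r\Delta(D')$, with equality for $D'=D$. Hence $\Sigma(Y\cap D')-2\Delta(D')$ is largest for $D'=D$.

\emph{Extension of scalars.} Make $M=D\otimes_{\F_2}\kappa$ a Frobenius module by letting $F$ double the first factor and square the second. Write $\bar x\otimes1=\sum_{i<f}x^{(i)}$, where $a\in\F$ acts on $x^{(i)}$ by $a^{2^i}$. Let $Z$ be the sequence of all the $x^{(i)}$.

The function $\Sigma(Z\cap M')-2\Delta(M')$ is supermodular on the submodules of $M$, so there is a unique largest submodule at which it is maximal. By uniqueness, this submodule is stable under $\F^\times$ and under the Frobenius automorphism of $\kappa$. It therefore equals $D'\otimes\kappa$ for some $D'$ as above, and the value there is $f(\Sigma(Y\cap D')-2\Delta(D'))$. So the maximum is attained at $M$, which means that $\mu(M,Z)=\Delta(M)$. Lemma~\ref{weights} gives sets $J_x\subset\{0,\dots,f-1\}$ such that $\prod_x\prod_{i\in J_x}x^{(i)}$ is non-zero and of top degree in $B(M)$.

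\emph{Return to the group.} Filter the group algebra $\kappa[G_1]$ by giving a product $\prod(\delta_{g_j}-1)$ degree at least $\sum w(g_j)$. Since $(\delta_g-1)^2=\delta_{2g}-1$, the rule $\bar g\mapsto\delta_g-1$ defines a surjection from $B(M)$ to the associated graded algebra. Both have dimension $|G_1|$, so it is an isomorphism. The last non-zero step of the filtration is annihilated by the augmentation ideal, and is thus spanned by $\sum_{g\in G_1}\delta_g$.

If $J_x$ is non-empty, put $n=\sum_{i\in J_x}2^i$ and let $\theta_x\in\kappa[G_1]$ be the image of $\theta_n$ under $z\mapsto zx$ and reduction modulo $2$. Otherwise put $\theta_x=1$. Then $\theta_x$ is supported on $\{[a]x:a\in\F\}$. By Lemma~\ref{stick}, its leading term is a non-zero multiple of $\prod_{i\in J_x}x^{(i)}$. Hence $\prod\theta_x$ is a non-zero multiple of $\sum\delta_g$, and every $g\in G_1$ is represented.
\end{proof}

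\section{Local Systems with $p\neq2$ or $k\neq2^\tau$}\label{first}

Put $\gamma=\tau+1$ and $\mathfrak c=p^\gamma O$ if $p$ is odd or $\tau=0$. Otherwise put $\gamma=\tau+2$ and $\mathfrak c=Q\pi O$. In both cases $p^\gamma\in\mathfrak c$, and $1+\mathfrak c$ consists of $k$-th powers. Let $\rho=1/\varphi(p^\gamma)$, let $\Gamma$ be the group of $k_0$-th powers in $\F^\times$, and let $\sigma_0$ be the least digit sum of a positive multiple of $|\Gamma|$. Since $q-1$ divides $k_0|\Gamma|$, Lemma~\ref{digits} gives
\begin{align}\label{sigma}
\sigma(k_0)\,\sigma_0\ge f(p-1).
\end{align}

For $\mathbf x=(x_0,\dots,x_{N-1})\in\F^N$ put
\[
y_j(\mathbf x)=\Big(\sum_{l\ge j}[x_l]\pi^{k_0l}\Big)^{p^\tau},\qquad\lambda(\mathbf x)=\prod_j\lambda(x_j),
\]
where $\lambda(0)=1$, $\lambda(x)=-1/|\Gamma|$ on $\Gamma$, and $\lambda(x)=0$ elsewhere. If $\lambda(\mathbf x)\ne0$ and $x_j$ is the first non-zero coordinate, then $y_0(\mathbf x)$ is a $k$-th power and generates $\pi^{kj}O$. The sum $\sum_x\lambda(x)[x]^m$ is a $p$-adic integer, and it vanishes unless $m$ is a positive multiple of $|\Gamma|$. Therefore
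\begin{align}\label{small}
v\Big(\sum_{\mathbf x}\lambda(\mathbf x)\Psi(\mathbf x)\Big)\ge N\rho'\sigma_0\qquad\text{for all }\Psi\in\cR(\rho').
\end{align}

\begin{Lemma}\label{generic}
A non-trivial solution in $K$ always exists if $s>2Rk^2$. It exists for $s>Rk^2$ unless $p=2$, $\tau\ge1$, and either $k_0=1$, or $k_0=3$ and $f$ is even.
\end{Lemma}
\begin{proof}
Put $\mathfrak c_j=\pi^{kj}\mathfrak c$. For every character of each $\mathfrak c_j$, fix an extension to $O$. Given a character $\chi$ of $O$, let $\chi_j$ be the fixed extension of its restriction to $\mathfrak c_j$, and let $\chi_{-1}=\chi$. Then $\eta_j=\chi_{j-1}/\chi_j$ is trivial on $\mathfrak c_j$. Define
\[
\Psi_\chi(\mathbf x)=\prod_{j=0}^{N-1}\eta_j(y_j(\mathbf x)),\qquad\Phi(\chi)=\sum_{\mathbf x}\lambda(\mathbf x)\Psi_\chi(\mathbf x).
\]
The vector $\mathbf x=\mathbf0$ contributes $1$. If $x_j$ is the first non-zero coordinate and $y=y_0(\mathbf x)$, the factors with index at most $j$ multiply to $\chi(y)/\chi_j(y)$. Thus $\Psi_\chi(\mathbf x)/\chi(y)$ depends only on the restriction of $\chi$ to $\mathfrak c_j$. On the characters of $O/\pi^{kN+n}O$, Fourier inversion writes it as a linear combination of values $\chi(z)$ with $z\in\mathfrak c_j$. For $\lambda(\mathbf x)\ne0$, each $y+z$ is a $k$-th power generating $\pi^{kj}O$. So $\Phi$ is a test function.

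Expand $y_j(\mathbf x)$ by the multinomial theorem. By Legendre's formula, a monomial $[\mathbf x^{\mathbf n}]$ whose multinomial coefficient has valuation $i$ satisfies $\sigma(\mathbf n)=1+i(p-1)\le p^i$. Its full coefficient $c$ lies in $p^i\pi^{kj}O$. The character $z\mapsto\eta_j(cz)$ of $W$ is therefore trivial for $i\ge\gamma$, and otherwise has order dividing $p^{\gamma-i}$. Lemma~\ref{slope} shows that $\Psi_\chi\in\cR(\rho)$. By \eqref{small}, Lemma~\ref{test} applies with $\delta=\rho\sigma_0/f$.

If $p$ is odd or $\tau=0$, then \eqref{sigma} gives $\delta\ge1/(p^\tau\sigma(k_0))\ge1/k$. Otherwise it gives $\delta\ge1/(2^{\tau+1}\sigma(k_0))\ge1/(2k)$. For odd $k_0\ge5$ one has $2\sigma(k_0)\le k_0$, so again $\delta\ge1/k$. If $k_0=3$ and $f$ is odd, then $\Gamma=\F^\times$ and $\sigma_0=f$, whence $\delta=2^{-\tau-1}\ge1/k$.
\end{proof}

\begin{Lemma}\label{three}
Let $p=2$, let $f$ be even, and let $k=3\cdot2^\tau$ with $\tau\ge1$. Then a non-trivial solution in $K$ exists for $s>Rk^2$.
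\end{Lemma}
\begin{proof}
Keep the notation of the previous proof. Here $\rho=1/Q$ and $\sigma_0\ge f/2$. Let $\zeta$ be a primitive $2Q$-th root of unity. On $W$ one can write $\eta_j(\pi^{kj}z)=\zeta^{\Tr([b_j]z)}\eta_j'(z)$ with a unique $b_j\in\F$ and with $\eta_j'$ of order dividing $Q$. Put $u_j=b_jx_j^{2^\tau}$. For a function $g$ on $\F$ with $g(0)=1$ and $g(u+1)=g(u)$, replace $\Psi_\chi$ by $\Psi_\chi\prod_jg(u_j)$.

This still gives a test function. To see this, let $x_j$ be the first non-zero coordinate. The restriction of $\chi$ to the group $\mathfrak c_j+[x_j]^{2^\tau}\pi^{kj}QT$ determines $b_l$ for $l>j$. It also determines the character $t\mapsto(-1)^{\Tr([u_j]t)}$ of $T$, and hence $u_j$ modulo $\F_2$. By Lemma~\ref{powers}, adding an element of this group to $y_0(\mathbf x)$ leaves it a $k$-th power.

Every monomial of $y_j(\mathbf x)$ other than $[x_j]^{2^\tau}$ carries an extra factor $\pi$, which halves the bound for the order of its character. So the new $\Psi_\chi$ is an element of $\cR(2\rho)$ times $\prod_jh(u_j)$, where $h(u)=g(u)\zeta^{\Tr[u]}$. It remains to choose $g$.

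From $[1+u]^Q\equiv(1+[u])^Q\bmod2Q$ one obtains
\begin{align}\label{carry}
\Tr([1+u]-[u])\equiv f+\sum_{0<a<Q}\binom Qa\Tr[u^a]\mod2Q.
\end{align}
If $\binom Qa$ has valuation $i$, then $1\le\sigma(a)\le i\le2^{i-1}$. By Lemma~\ref{slope}, the function $h_1(u)=\zeta^{\Tr([u]-[1+u])}$ lies in $\cR(2\rho)$. Its values are $Q$-th roots of unity, since $f$ is even. Fix a function $\epsilon:\F\to\{0,1\}$ which is additive modulo $2$ and has $\epsilon(1)=1$, and put $u'=u+\epsilon(u)$. Then $(u+1)'=u'$.

\emph{Case $f\ge6$.} Take $g(u)=\zeta^{-\Tr[u']}$, so that $h=1+\epsilon\cdot(h_1-1)$. Lemma~\ref{slope} gives $(-1)^\epsilon\in\cR(1)$. Hence $\epsilon(u)=\sum_{m\ge1}c_m[u]^m$ with $v(c_m)\ge\sigma(m)-1$. As $v(1-\zeta^2)=2\rho\le1$, it follows that $(1-\zeta^2)h\in\cR(2\rho)$. Now \eqref{small} gives
\[
v(\Phi)\ge2\rho N(\sigma_0-1)\ge2^{-\tau}N(f/2-1)\ge fN/k.
\]

In the two remaining cases it suffices to show that, for every $b\in\F$, the function $\phi(x)=h(bx^{2^\tau})$ agrees on $\Gamma\cup\{0\}$ with an element of $\cR(2\rho)$. For then $v(\Phi)\ge2\rho N\sigma_0\ge fN/k$.

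\emph{Case $f=2$.} Take the same $g$. Here $\Gamma=\{1\}$, and $1+(\phi(1)-1)[x]$ is the required element.

\emph{Case $f=4$.} Let $\omega\in\F$ have order $3$, and put $a(u)=\tr(\omega u^3)\in\{0,1\}$. Then $a(u+1)\equiv a(u)+\tr u\bmod2$, while \eqref{carry} is congruent to $2\tr u$ modulo $4$. With $g(u)=\zeta^{2a(u')-\Tr[u']}$, the value $h(u)$ is therefore $\zeta^{2a(u)}$ times a power of $\zeta^4$. Since $|\Gamma|=5$, one has $\phi(x)=1+\sum c_m[x]^m$ on $\Gamma\cup\{0\}$, where $m$ runs over $1,2,4,8,5$ and
\[
c_m=\tfrac15\sum_{x\in\Gamma}(\phi(x)-1)[x]^{-m}.
\]
Each $c_m$ is divisible by $1-\zeta^2$. Moreover $\sum_{x\in\Gamma}a(bx)$ is even, because $\sum_{x\in\Gamma}x^3=0$. Hence $c_5$ is divisible by $(1-\zeta^2)^2$, as required.

In all cases Lemma~\ref{test} applies with $\delta=1/k$.
\end{proof}

\section{Local Systems with $p=2$ and $k=2^\tau$}\label{second}

Let $p=2$ and $k=2^\tau\ge16$. The next two lemmata verify the hypothesis of Lemma~\ref{separate}. In both, $X$ is a sequence in a finite $W$-module $G$ with $|X|>k\ell(G)$.

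\begin{Lemma}\label{random}
If $f=1$, then $X$ satisfies a non-trivial relation with coefficients in $U\cup\{0\}$.
\end{Lemma}
\begin{proof}
Here $U=1+4k\Z_2$ and $|G|=2^\ell$ with $\ell=\ell(G)$. Suppose that there is no relation. For each $x\in X$ and each possible value $z$ of $\chi(4kx)$, choose a $4k$-th root $r_x(z)$ of $z$, uniformly and independently. Put $\omega_x(\chi)=\chi(x)/r_x(\chi(4kx))$. As a function of $\chi$, this is a linear combination of the $\chi(ux)$ with $u\in U$. Hence, for every choice of the roots,
\[
\sum_{\chi\in\widehat G}\ \prod_{x\in X}(1-\omega_x(\chi))=2^\ell.
\]
Some summand has valuation at most $\ell$, so that $\sum_\chi\prod_x2^{-4v(1-\omega_x(\chi))}\ge2^{-4\ell}$. For fixed $\chi$, the $\omega_x(\chi)$ are independent and uniform among the $4k$-th roots of unity. Taking expectations gives $\beta^{|X|}\ge2^{-5\ell}$, where
\[
\beta=\frac1{4k}\sum_{j=0}^{\tau+1}2^j\,2^{-4/2^j},\qquad 4k(1-\beta)=1+\sum_{j=0}^{\tau+1}2^j\big(1-2^{-4/2^j}\big).
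\]
For $j=0,\dots,6$, the terms of the last sum are at least $0.93$, $1.5$, $2$, $2.34$, $2.54$, $2.65$ and $2.71$. For $\tau=4$ this gives $\beta^k<(4/5)^{16}<2^{-5}$. For $\tau\ge5$ it gives $\beta^k<\exp(-15/4)<2^{-5}$. Both contradict $|X|>k\ell$.
\end{proof}

\begin{Lemma}\label{large}
If $f\ge2$, then $X$ satisfies a non-trivial relation with coefficients in $U\cup\{0\}$.
\end{Lemma}
\begin{proof}
A zero member gives a relation. Otherwise Lemma~\ref{minimal} allows one to assume that $G\ne0$ and that $X$ is $k$-dense. A $1$-dense sequence generates $G$. By Lemma~\ref{packing}, $X$ therefore contains disjoint subsequences $X_1$, $X_2$ and $X'$, where $X_1$ and $X_2$ are bases of $G/2G$ and $X'$ is $(k-2)$-dense.

Write each $x\in X_2$ as a row $\mathbf c_x$ of coordinates with respect to $X_1$, and expand the entries in a basis of $\F$ over $\F_2$. Since the determinant is multilinear and non-zero, there are $\F_2$-linear maps $\phi_x:\F\to\F_2$ for which the rows $\phi_x(\mathbf c_x)$ are independent. As $f\ge2$, one can choose $\xi_x\in\F^\times$ with $\phi_x(\xi_x^{-1})=0$. Put $\xi_x=1$ for $x\in X_1$. Then
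\begin{align}\label{span}
\sum_{x\in X_1\cup X_2}T[\xi_x]x=G.
\end{align}
Indeed, the left side is a subgroup containing $2G$. If it were proper, it would be annihilated by $\tr\circ\alpha$ for some non-zero $\F$-linear form $\alpha$ on $G/2G$. This means that $\xi_x\alpha(x)\in\F_2$ for all $x\in X_1\cup X_2$. The values of $\alpha$ on $X_1$ would then form a non-zero vector over $\F_2$ orthogonal to all rows $\phi_x(\mathbf c_x)$, which is impossible.

For $\tau\ge4$ one has $k-2\ge4k/5\ge2(2k-1)/(\tau+1)$. Lemma~\ref{covering}, applied to $G/2kG$, gives elements $a_x\in\F$ with
\[
\sum_{x\in X'}[a_x]x+\sum_{x\in X_1\cup X_2}[\xi_x]x\in2kG.
\]
By \eqref{span}, this sum becomes zero when the $[\xi_x]$ are multiplied by suitable elements of $1+2kT$.
\end{proof}

Lemmata~\ref{separate}, \ref{random} and~\ref{large} cover the non-exceptional degrees $2^\tau$ for $p=2$. Together with Lemmata~\ref{generic} and~\ref{three}, this proves Theorem~\ref{local}.

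\section{Systems over Number Fields}\label{fields}

The case $k=1$ is trivial and $k=2$ is exceptional, so let $k\ge3$. Let $L$ have degree $n$, ring of integers $\mathfrak o$ and different $\mathfrak d$. Put $L_\infty=L\otimes\mathbb R$, and give $\T=L_\infty/\mathfrak d^{-1}$ total measure $1$. For $\alpha\in L_\infty$ with conjugates $\alpha^{(1)},\dots,\alpha^{(n)}$, put $|\alpha|=\max|\alpha^{(j)}|$ and $\psi(\alpha)=\exp(2\pi i\sum\alpha^{(j)})$. Let $\|\alpha\|$ be the distance from $\alpha$ to $\mathfrak d^{-1}$.

Fix a function $w$ on $L_\infty$ which is a product, over the infinite places, of smooth non-negative functions of compact support, with $w(0)>0$. For large $P$ define
\[
S(\alpha)=\sum_{x\in\mathfrak o}w(x/P)\psi(\alpha x^k).
\]
Let $\mathfrak m$ be the set of $\alpha\in\T$ such that $\|h\alpha\|>P^{1-k}$ for all $h\in\mathfrak o$ with $0<|h|\le2kP$. For $\gamma\in L/\mathfrak d^{-1}$ let $\mathfrak q=\mathfrak q(\gamma)$ be its annihilator in $\mathfrak o$. For $b\in(\mathfrak{qd})^{-1}$ and $\beta,\beta'\in L_\infty$ put
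\[
C(\gamma,b)=\frac1{N\mathfrak q}\sum_{x\bmod\mathfrak q}\psi(\gamma x^k+bx),\qquad J(\beta,\beta')=\int_{L_\infty}w(z)\psi(\beta z^k-\beta'z)\,dz,
\]
where $dz$ gives $\mathfrak o$ covolume $1$.

\subsection{Mean Values}

\begin{Lemma}\label{vmvt}
Let $d_1,\dots,d_r$ be distinct natural numbers and $t=r(r+1)/2$. The system $\sum_{i\le t}(x_i^{d_j}-y_i^{d_j})=0$ $(1\le j\le r)$ has $O(P^{nt+\varepsilon})$ solutions in $\mathfrak o$ with $|x_i|,|y_i|\le P$.
\end{Lemma}
\begin{proof}
See~\cite[Section 15]{W3}, where Theorem 1.1 of that paper is extended to number fields.
\end{proof}

\begin{Lemma}\label{hua}
One has $C(\gamma,b)\ll(N\mathfrak q)^{\varepsilon-1/k}$, uniformly in $b$.
\end{Lemma}
\begin{proof}
See~\cite{Hua}.
\end{proof}

The next lemma carries arguments of Wooley~\cite{W1} and Bourgain~\cite{Bou} over to $L$.

\begin{Lemma}\label{minor}
If $k^2<u\le k^2+k$, then $\int_{\mathfrak m}|S|^u=o(P^{n(u-k)})$.
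\end{Lemma}
\begin{proof}
Apply Lemma~\ref{vmvt} to the exponents $1,\dots,k-2,k$. By orthogonality, the bound persists if the right sides of the first $k-2$ equations are replaced by arbitrary $h_j\in\mathfrak o$. Summing over $|h_j|\ll P^j$ gives
\begin{align}\label{lower}
\int_\T|S|^{k(k-1)}\ll P^{n(k-1)^2+\varepsilon}.
\end{align}

Now let $2t=k(k+1)$ and $g(\boldsymbol\alpha)=\sum w(x/P)\psi(\alpha_1x+\dots+\alpha_kx^k)$. Then
\[
|S(\alpha_k)|^{2t}=\sum_{\mathbf h\in\mathfrak o^{k-1}}\int_{\T^{k-1}}|g(\boldsymbol\alpha)|^{2t}\psi(-\alpha_1h_1-\dots-\alpha_{k-1}h_{k-1})\,d\alpha_1\cdots d\alpha_{k-1},
\]
and only terms with $|h_j|\ll P^j$ are non-zero. Insert a smooth cut-off equal to $1$ on the range of $h_{k-1}$. Sum over $h_{k-1}$ by Poisson's formula and over the other $h_j$ trivially. With $\Theta(\alpha)=(1+P^{k-1}\|\alpha\|)^{-n-1}$, this gives
\[
\int_{\mathfrak m}|S|^{2t}\ll P^{nk(k-1)/2}\int_{\T^{k-1}\times\mathfrak m}|g(\boldsymbol\alpha)|^{2t}\Theta(\alpha_{k-1})\,d\boldsymbol\alpha.
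\]

Let $y\in\mathfrak o$ with $|y|\le P$. Replace $x$ by $x-y$ in $g$, and take the coefficients of the shifted polynomial as new variables. This preserves the measure and $\alpha_k$, and changes the last factor to $\Theta(\alpha_{k-1}+ky\alpha_k)$. Let $g_0$ be the unweighted sum over a box $|x|\ll P$ containing the supports of all the shifted weights. By Fourier inversion of $w$, the shifted sum has modulus at most
\[
\int|\widehat w(\xi)|\,|g_0(\alpha_1+\xi/P,\alpha_2,\dots,\alpha_k)|\,d\xi.
\]
Since $k\ge3$, H\"older's inequality and a translation in $\alpha_1$ bound the integral over $\T^{k-1}\times\mathfrak m$ by a constant times
\[
\int_{\T^{k-1}\times\mathfrak m}|g_0(\boldsymbol\alpha)|^{2t}\Theta(\alpha_{k-1}+ky\alpha_k)\,d\boldsymbol\alpha.
\]
For $\alpha_k\in\mathfrak m$ the points $ky\alpha_k$ are $P^{1-k}$-separated, so the sum of the last factor over $y$ is bounded. Averaging over $y$ and using Lemma~\ref{vmvt} yields
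\begin{align}\label{upper}
\int_{\mathfrak m}|S|^{k(k+1)}\ll P^{nk(k-1)/2-n+nt+\varepsilon}=P^{n(k^2-1)+\varepsilon}.
\end{align}
H\"older's inequality between \eqref{lower} and \eqref{upper} gives the exponent $n(u-k)-n(u-k^2)/k+\varepsilon$.
\end{proof}

For $Y\ge1$ let $\mathfrak N(Y)\subset\T$ be the set of all $\gamma+\beta$ with $N\mathfrak q(\gamma)\le Y$ and $|\beta|\le YP^{-k}$.

\begin{Lemma}\label{tail}
If $k^2<u\le k^2+k$, then $\int_\T|S|^u\ll P^{n(u-k)}$ and
\[
\lim_{Y\to\infty}\limsup_{P\to\infty}P^{-n(u-k)}\int_{\T\setminus\mathfrak N(Y)}|S|^u=0.
\]
Moreover, $\sum_\gamma|C(\gamma,0)|^u$ and $\int|J(\beta,0)|^ud\beta$ converge.
\end{Lemma}
\begin{proof}
Put $\Lambda(\beta)=\prod_j(1+|\beta^{(j)}|)$. If $\alpha\notin\mathfrak m$, then $h\alpha=a+\delta$ with $a\in\mathfrak d^{-1}$, $|\delta|\le P^{1-k}$ and $0<|h|\le2kP$. Thus $\alpha=\gamma+P^{-k}\beta$ with $\gamma=a/h$ and $\beta=P^k\delta/h$. Since $h\in\mathfrak q$,
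\begin{align}\label{height}
N\mathfrak q\cdot\Lambda(\beta)\le\prod_j\big(|h^{(j)}|+P^k|\delta^{(j)}|\big)\ll P^n.
\end{align}

Poisson's formula gives $S(\alpha)=P^n\sum_bC(\gamma,b)J(\beta,Pb)$, where $b$ runs over $(\mathfrak{qd})^{-1}$. At each infinite place, apply van der Corput's lemma for the $k$-th derivative in one real direction, or integrate by parts if the linear term dominates. This shows that, for every fixed $A$,
\[
J(\beta,\beta')\ll\Lambda(\beta)^{-1/(2k)}\prod_j\Big(1+\frac{|\beta'^{(j)}|}{1+|\beta^{(j)}|}\Big)^{-A}.
\]
The non-zero elements of a fractional ideal $\mathfrak a$ have norm at least $N\mathfrak a$ in absolute value. Hence a box $|b^{(j)}|\le r_j$ contains $O(1+\prod r_j/N\mathfrak a)$ elements of $\mathfrak a$. Apply this to the dyadic dilates of the box with $r_j=(1+|\beta^{(j)}|)/P$. By \eqref{height} and Lemma~\ref{hua},
\[
S(\alpha)\ll P^n(N\mathfrak q)^{\varepsilon-1/k}\Lambda(\beta)^{-1/(2k)}.
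\]
At most $N\mathfrak q$ elements $\gamma$ have annihilator $\mathfrak q$, and $u>2k$. So $\sum_\gamma(N\mathfrak q)^{u(\varepsilon-1/k)}$ and $\int\Lambda^{-u/(2k)}$ converge. All claims follow from this and Lemma~\ref{minor}.
\end{proof}

\subsection{Proof of Theorem~\ref{global}}

A zero column gives a solution. Otherwise apply Lemma~\ref{minimal} with $c=k^2$, set the unused variables equal to zero, and change coordinates. One may then assume that the columns lie in $\mathfrak o^R$, that $s=Rk^2+1$, and that
\begin{align}\label{stable}
|X\setminus V|>k^2(R-\dim V)
\end{align}
for all proper subspaces $V$. This condition involves only the ranks of sets of columns, so it holds over every completion.

Lemma~\ref{nonsing} now gives a non-singular solution at every place. Its hypothesis holds at the finite places by Theorem~\ref{local}, and at the infinite places because every element there is a $k$-th power. After scaling, $w$ is positive at all coordinates of the resulting solution in $L_\infty^s$.

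Put $u=s/R$. By \eqref{stable} and Lemma~\ref{packing}, the columns split into $k^2$ bases after any one of them is removed. Doing this for each column gives $sk^2$ bases, in which every column occurs $Rk^2$ times. Each basis defines a measure-preserving endomorphism of $\T^R$. H\"older's inequality therefore gives
\begin{align}\label{holder}
\int_{\T^R}\prod_{i=1}^s|g_i(\boldsymbol\alpha\cdot\mathbf a_i)|\,d\boldsymbol\alpha\le\prod_{i=1}^s\Big(\int_\T|g_i|^u\Big)^{1/u}
\end{align}
for all measurable $g_i$. Up to a constant, the same holds with $L_\infty$ or the discrete group $L/\mathfrak d^{-1}$ in place of $\T$. By Lemma~\ref{tail}, the singular series and the singular integral
\[
\mathfrak S=\sum_{\boldsymbol\gamma\in(L/\mathfrak d^{-1})^R}\prod_iC(\boldsymbol\gamma\cdot\mathbf a_i,0),\qquad\mathfrak J=\int_{L_\infty^R}\prod_iJ(\boldsymbol\beta\cdot\mathbf a_i,0)\,d\boldsymbol\beta
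\]
converge absolutely. Thus $\mathfrak S$ is the absolutely convergent product of the densities of solutions at the finite places, and $\mathfrak J$ is the weighted density at infinity. The non-singular solutions make all these densities positive.

The weighted number of solutions of \eqref{system} in $\mathfrak o^s$ is
\[
\mathcal N(P)=\int_{\T^R}\prod_iS(\boldsymbol\alpha\cdot\mathbf a_i)\,d\boldsymbol\alpha.
\]
Let $\mathfrak M(Z)$ be the union of the boxes $\{\boldsymbol\gamma+P^{-k}\boldsymbol\beta:|\boldsymbol\beta|\le Z\}$ with $Z!\,\boldsymbol\gamma=\mathbf0$ in $\T^R$. Suppose that all $\boldsymbol\alpha\cdot\mathbf a_i$ lie in $\mathfrak N(Y)$. Solving for $\boldsymbol\alpha$ with one basis shows that $\boldsymbol\alpha\in\mathfrak M(Z)$, provided $Z$ is large in terms of $Y$ and the columns. Hence, by \eqref{holder} and Lemma~\ref{tail},
\[
\lim_{Z\to\infty}\limsup_{P\to\infty}P^{-n(s-Rk)}\int_{\T^R\setminus\mathfrak M(Z)}\prod_i|S(\boldsymbol\alpha\cdot\mathbf a_i)|\,d\boldsymbol\alpha=0.
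\]
For fixed $Z$ and large $P$ the boxes are disjoint. Riemann sums show that $P^{-n}S(\gamma+P^{-k}\beta)$ tends to $C(\gamma,0)J(\beta,0)$ for fixed $\gamma$, uniformly for bounded $\beta$. Letting first $P$ and then $Z$ tend to infinity gives
\[
\mathcal N(P)\sim\mathfrak S\,\mathfrak J\,P^{n(s-Rk)}.
\]
The trivial solution contributes a bounded amount, so Theorem~\ref{global} follows.\qed

\end{document}
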